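\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\epsilon}

\title[Second class particles in the KPZ field]{Convergence of second class particles to a diffusion in the KPZ field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify the scaling limit of the trajectory of a second class particle in the regime of the KPZ equation. In weakly asymmetric exclusion, finitely many such particles converge, together with the height function $H$, to conditionally independent solutions of $dX=-\partial_xH(t,X)\,dt+dB$. This singular equation has pathwise uniqueness and explicit quenched transition probabilities. The same limit arises, in finite-dimensional distributions, for stationary zero-range processes that have no microscopic Hopf-Cole transform.
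\end{abstract}

\maketitle

\section{Introduction and context}

Take two copies of an attractive conservative particle system on $\Z$ that differ by one particle, and run them with the same Poisson clocks. They differ by exactly one particle at all later times, and this discrepancy is called a \emph{second class particle}. It marks the position of a shock \cite{FF94}, its law is the two-point function of the system \cite{BS07}, and bounds on its displacement give the KPZ exponents of the asymmetric simple exclusion process (ASEP) \cite{BS10}.

Bertini and Giacomin \cite{BG97} proved that when the asymmetry is $\e^{1/2}$, the diffusively rescaled height function of ASEP converges to the solution of
\begin{equation}\label{KPZ}\tag{KPZ}
\partial_tH=\tfrac12\partial_x^2H+\tfrac12(\partial_xH)^2+\xi,
\end{equation}
where $\xi$ is space-time white noise. In equilibrium this was extended to zero-range processes and other models \cite{GJS15,GP18}. Much less is known about the second class particle in this regime. Bal\'azs, Quastel and Sepp\"al\"ainen \cite{BQS11} showed that in stationary ASEP its annealed law at one fixed time converges to the two-point function of $\partial_xH$. That function is also the annealed law of a polymer endpoint, see \cite{GK23}. In the different regime of total asymmetry, Rahman and Vir\'ag \cite{RV25} found the limit of the whole trajectory by means of last passage percolation. See \cite{FF94,BD26} for shocks and rarefaction fans in ASEP. To our knowledge, in the regime of \eqref{KPZ} neither the limit of the trajectory nor its joint law with the height function has been identified for any model.

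The purpose of this paper is to find that limit. Formally, a small perturbation $w$ of $\partial_xH$ solves $\partial_tw=\frac12\partial_x^2w+\partial_x(w\,\partial_xH)$, which is the forward equation of
\begin{equation}\label{SDE}
dX_t=-\partial_xH(t,X_t)\,dt+dB_t.
\end{equation}
This is the passive slider of the physics literature \cite{DK02}. Its drift is a time-dependent distribution of regularity just below $-1/2$. Delarue and Diel \cite{DD16} constructed weak solutions of the related polymer equation, in which $H$ runs backward in time. We give \eqref{SDE} a meaning in Definition \ref{sol}. Write $Z_t(x)=e^{H(t,x)}$, and let $\mathcal Z(t,y|s,z)$ be the fundamental solution of the stochastic heat equation driven by $\xi$.

\begin{thm}\label{main1}
Consider weakly asymmetric ASEP with admissible initial data and $k$ second class particles ranked by priority. The rescaled height function and the $k$ rescaled trajectories converge jointly in law, locally uniformly, to $(H,X^1,\dots,X^k)$. Here $H$ solves \eqref{KPZ}, and the $X^j$ are the pathwise unique solutions of \eqref{SDE} driven by independent Brownian motions that are independent of $\xi$. Given $\xi$ and the initial data, the $X^j$ are independent Markov processes with
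\begin{equation}\label{K}
\PP(X_t\le y\,|\,X_s=x)=K_{s,t}(x,y):=\frac1{Z_t(y)}\int_x^\infty\mathcal Z(t,y|s,z)Z_s(z)\,dz .
\end{equation}
\end{thm}

\begin{thm}\label{main2}
Consider a stationary weakly asymmetric attractive zero-range process that satisfies the hypotheses of \cite{GJS15}, at a density where the flux has nonzero curvature. The density field and one second class particle converge jointly, in finite-dimensional distributions, to $(\partial_xH,X)$ as in Theorem \ref{main1}, with $H(0,\cdot)$ a two-sided Brownian motion.
\end{thm}

Precise versions are Theorems \ref{asep} and \ref{zrp}. The obstacle to a direct proof is the drift. After rescaling, it is $\e^{-1/2}$ times a local function of the configuration seen from the particle. The process seen from the particle does not preserve the product measures, so the usual Boltzmann-Gibbs estimates do not apply to it. We will never estimate this drift.

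Instead we adapt an idea of Parekh \cite{Par21}, who proved that basically coupled exclusion processes converge to KPZ solutions with one common noise. He showed that two noises must coincide if they are uncorrelated on disjoint sets and the two solutions differ by a function of finite variation. Attractivity supplies the finite variation, so the correlation of the noises never has to be computed. A single second class particle changes the rescaled height by a step of size $\e^{1/2}$, which that theorem cannot see. We divide by $\e^{1/2}$ and prove a first-order version of it, Theorem \ref{rig}. The same two properties force the step to respond to $\xi$ exactly as the linearized equation does, and this determines its law.

The hypotheses of Theorem \ref{rig} are easy to verify for ASEP, using G\"artner's transform. For zero-range processes there is no such transform. There we show that the effect of adding one particle converges strongly to the derivative of the KPZ semigroup, and we control increments by a monotone sandwich.

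As one application, start ASEP from densities $\frac12\mp c\,\e^{1/2}$ on the left and right of the origin, with a second class particle at the origin. For $c>0$ this is a weak shock. If $Z^-$ and $Z^+$ are the solutions started from the two halves of $Z_0$, then \eqref{K} says that the limiting shock position has quenched distribution function $Z_t^+/(Z_t^++Z_t^-)$. Ratios of this kind describe competition interfaces of lattice polymers \cite{GRSY15}. This law has no atoms, so the limit is not a function of $H$. This contrasts with the totally asymmetric case \cite{RV25}.

\medskip
\noindent\textbf{Outline:} Section 2 contains the continuum results. Subsections 3.1 and 3.2 set up ASEP and recall the theorem of Bertini and Giacomin. Theorem \ref{main1} is proved in Subsection 3.3 and Theorem \ref{main2} in Subsection 3.4. Subsection 3.5 lists some remaining questions.

\section{A result about steps carried by KPZ solutions}

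We write $(f,g)=\int_\R fg$ and $p_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. Test functions belong to $C_c^\infty(\R)$. Fix a filtration $(\F_t)$ satisfying the usual conditions. Let $\xi$ be an adapted white noise whose restriction to times after $t$ is independent of $\F_t$.

\begin{defn}[Hopf-Cole solution]
An $\F_0$-measurable continuous function $H_0$ is admissible if $\inf_xH_0(x)/(1+|x|)>-\infty$ a.s., and for every $n$ there are $C,a$ with $\E e^{nH_0(x)}\le Ce^{a|x|}$. The solution of \eqref{KPZ} is $H=\log Z$, where $Z$ is the mild solution of
\begin{equation}\label{SHE}
\partial_tZ=\tfrac12\partial_x^2Z+Z\xi,\qquad Z_0=e^{H_0}.
\end{equation}
\end{defn}

We use the following standard facts \cite{Wal86,Mue91,AJRS22}. The field $Z$ is continuous and strictly positive. For all $n,T$ there are $C,a$ such that
\begin{equation}\label{mom}
\sup_{t\le T}\E Z_t(x)^n\le Ce^{a|x|}.
\end{equation}
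The fundamental solution $\mathcal Z(t,y|s,z)$ is positive, depends only on the noise in $[s,t]$, has mean $p_{t-s}(y-z)$, and is invariant in law under spatial shifts. For an $\F_s$-measurable $x\in[-\infty,\infty]$, the field
\[
Z^{s,x}_t(y):=Z_t(y)K_{s,t}(x,y),\qquad t>s,
\]
is the continuous solution of the equation in \eqref{SHE} started at time $s$ from $Z_s1_{[x,\infty)}$.

\begin{lem}\label{tail}
Let $s<t$ and let $x$ be finite and $\F_s$-measurable. In probability, $K_{s,t}(x,y)$ tends to $1$ as $y\to\infty$ and to $0$ as $y\to-\infty$.
\end{lem}

\begin{proof}
By \eqref{mom}, $\int e^{-c|z|}Z_s(z)dz<\infty$ a.s.\ for some $c$. Hence, for large $y$ and a finite random constant $C$,
\[
\E[Z_t(y)-Z_t^{s,x}(y)\,|\,\F_s]=\int_{-\infty}^xp_{t-s}(y-z)Z_s(z)dz\le Ce^{-y^2/4(t-s)}.
\]
Admissibility gives $Z_t(y)\ge e^{-C(2+|y|)}\int_y^{y+1}\mathcal Z(t,y|0,z)dz$. The last integral is positive and its law does not depend on $y$. Dividing gives the first limit. The second is symmetric.
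\end{proof}

For a field $U$ and a test function $\phi$, put
\[
M^U_t(\phi):=(U_t,\phi)-(U_0,\phi)-\frac12\int_0^t(U_s,\phi'')ds.
\]
Thus $M^Z(\phi)=\iint Z\phi\,d\xi$. The conditions in the next theorem correspond to those of \cite[Corollary 2.4]{Par21}. The finite variation condition imposed there is built into the form of $Y$.

\begin{thm}\label{rig}
Let $X$ be an adapted c\`adl\`ag process in $[-\infty,\infty]$ with $X_0$ finite, and let $Y_t:=Z_t1_{[X_t,\infty)}$. Suppose that:
\begin{enumerate}
\item $M^Y(\phi)$ is a martingale for every test function $\phi$.
\item $[M^Y(\phi),M^Z(\psi)]+[M^Y(\psi),M^Z(\phi)]=0$ whenever $\phi,\psi$ have disjoint supports.
\end{enumerate}
Then $N(\phi):=M^Y(\phi)-\iint Y\phi\,d\xi$ is orthogonal to every stochastic integral against $\xi$, and for $s<t$,
\begin{equation}\label{quenched}
\PP\big(X_t\le y\,\big|\,\F_s\vee\sigma(\xi)\big)=K_{s,t}(X_s,y).
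\end{equation}
Each $X_t$ is a.s.\ finite. If $X$ is continuous, then a.s.\ it is finite at all times.
\end{thm}

Note that nothing is assumed about the bracket of $M^Y$ with itself.

\begin{proof}
\emph{Step 1: orthogonality.} Since $0\le Y\le Z$, the martingale $N(\phi)$ is square integrable. Project it on the stable subspace of stochastic integrals against $\xi$. This gives a predictable field $r_\phi$, square integrable on bounded time intervals and linear in $\phi$, such that
\[
\Big[N(\phi),\iint g\,d\xi\Big]_t=\int_0^t(r_\phi(s),g(s))\,ds
\]
for all square integrable predictable $g$. We show that $r_\phi=0$. The following statements hold for a.e.\ $(s,\omega)$.

First, if $\phi$ is supported in a compact interval $I$, then
\begin{equation}\label{loc1}
r_\phi(s,\cdot)=0\quad\text{when }X_s\notin I.
\end{equation}
Indeed, during a time interval in which $X$ stays to the left of $I$, we have $Y=Z$ on $I$. There $N(\phi)$ has the same increments as $\iint(Z-Y)\phi\,d\xi$, whose bracket is flat. During a time interval in which $X$ stays to the right of $I$, we have $Y=0$ on $I$. So $N(\phi)$ is locally constant on the open set of times at which $X_s$ and $X_{s-}$ lie strictly on the same side of $I$. The same is then true of its covariation with any continuous martingale. This set of times differs from $\{s:X_s\notin I\}$ by a countable set, which proves \eqref{loc1}.

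Second, we claim that
\begin{equation}\label{loc2}
r_\phi(s,\cdot)=0\quad\text{a.e.\ outside }\operatorname{supp}\phi.
\end{equation}
Let $\psi$ be supported in a compact interval $J$ disjoint from $\operatorname{supp}\phi$. Integrals against $\xi$ over disjoint sets are orthogonal, so condition (2) reads
\[
(r_\phi(s),Z_s\psi)+(r_\psi(s),Z_s\phi)=0.
\]
When $X_s\notin J$, the second term vanishes by \eqref{loc1}. Let $J$ range over intervals with rational endpoints, and $\psi$ over a countable dense family for each $J$. Since $Z>0$, we find that $r_\phi(s,\cdot)$ vanishes a.e.\ outside $\operatorname{supp}\phi\cup\{X_s\}$. This is \eqref{loc2}.

Now take a smooth partition of unity $(\chi_i)$ subordinate to intervals $I_i$ of length $\delta$, and write $r_\phi=\sum_ir_{\phi\chi_i}$. By \eqref{loc1}, only the indices with $X_s\in I_i$ contribute. By \eqref{loc2}, these terms are supported within distance $\delta$ of $X_s$. As $\delta$ is arbitrary and $r_\phi(s,\cdot)\in L^2(\R)$, we get $r_\phi=0$.

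\emph{Step 2: the quenched law.} Fix $s$, a bounded $\F_s$-measurable $A$, and $g\in C_c^\infty((s,\infty)\times\R)$. Let $\mathcal E$ be the stochastic exponential of $\iint g\,d\xi$. By Step 1, $d[M^Y(\phi),\mathcal E]_t=\mathcal E_t(Y_t,\phi g_t)dt$. The product rule and \eqref{mom} show that $m(t,y):=\E[A\mathcal E_tY_t(y)]$ is a weak solution of
\[
\partial_tm=\tfrac12\partial_y^2m+gm,\qquad t>s,
\]
with at most exponential growth in $y$. So is $\E[A\mathcal E_tZ_t^{s,X_s}(y)]$, and it has the same initial data. Such solutions are unique, so the two agree for a.e.\ $y$.

We may replace $\mathcal E_t$ by $\mathcal E_\infty$, and the variables $A\mathcal E_\infty$ are total in $L^2(\F_s\vee\sigma(\xi))$. Hence $\E[Y_t(y)|\F_s\vee\sigma(\xi)]=Z_t^{s,X_s}(y)$ for a.e.\ $y$. Dividing by $Z_t(y)$, which is measurable for this $\sigma$-field, gives \eqref{quenched} for a.e.\ $y$. Right continuity extends it to all $y$.

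\emph{Step 3: finiteness.} Lemma \ref{tail} and \eqref{quenched} with $s=0$ show that $X_t$ is a.s.\ finite. Suppose $X$ is continuous, and let $\tau$ be its hitting time of $+\infty$. Since $Y_\tau=0$, we have $(Y_t,\phi)1_{\tau\le t}=(Y_t,\phi)-(Y_{t\wedge\tau},\phi)$. By optional stopping, $\E[Y_t(y)1_{\tau\le t}]$ solves the heat equation with zero initial data, so it vanishes. Thus $X_t=+\infty$ a.s.\ on $\{\tau\le t\}$, and this event is null. The same argument for $Z-Y$ excludes $-\infty$.
\end{proof}

We next interpret \eqref{SDE}. Suppose that $\xi$ is smooth in space and that $dX=b\,dt+dB$. The It\^o-Wentzell formula applied to $\int_{X_t}^\infty Z_t\phi$ shows that $M^Y(\phi)$ has drift $-(\partial_xZ_t+bZ_t)(X_t)\phi(X_t)$. This vanishes exactly when $b=-\partial_xH$, which suggests the following definition.

\begin{defn}\label{sol}
Let $B$ be an $(\F_t)$-Brownian motion orthogonal to $\xi$. A continuous adapted real process $X$ solves \eqref{SDE} if $Y_t=Z_t1_{[X_t,\infty)}$ satisfies, for every test function $\phi$,
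\begin{equation}\label{weak}
M^Y_t(\phi)=\int_0^t\!\!\int_\R Y\phi\,d\xi-\int_0^tZ_s(X_s)\phi(X_s)\,dB_s.
\end{equation}
\end{defn}

\begin{prop}\label{pu}
Two solutions of \eqref{SDE} with the same $H_0,\xi,B$ and the same starting point are indistinguishable.
\end{prop}

\begin{proof}
We use Le Gall's local time method \cite[Section IX.3]{RY99}; compare \cite{HLM17} for a static Brownian potential. Let $\varrho(a)=a\log(2+1/a)$ and fix $R,T$. We first claim that
\begin{equation}\label{levy}
\int_0^T\Lambda_t\,dt<\infty\quad\text{a.s.},\qquad\text{where }\Lambda_t:=\sup_{x\ne x'\in[-R,R]}\frac{|Z_t(x)-Z_t(x')|^2}{\varrho(|x-x'|)}.
\end{equation}
Split the mild form of $Z_t$ into $p_t*Z_0$ and the stochastic convolutions over $|z|>R+1$ and over $|z|\le R+1$.

On $[-R,R]$, the first piece has increments at most $C\min(1,t^{-1/2}|x-x'|)$ with $C$ random and finite. It contributes $O(t^{-1/2})$ to $\Lambda_t$. The second piece has increments of order $|x-x'|$ in every $L^n$, by \eqref{mom}. By Kolmogorov's criterion its contribution has bounded expectation.

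In the third piece replace $Z$ by $Z\wedge n$. This changes nothing on an event whose probability tends to $1$ as $n\to\infty$. Since $\int_0^t\|p_r(x-\cdot)-p_r(x'-\cdot)\|_{L^2}^2dr\le C|x-x'|$, the increments are then sub-Gaussian with variance parameter $Cn^2|x-x'|$. By the Garsia-Rodemich-Rumsey inequality, the contribution has expectation at most $Cn^2$. This proves \eqref{levy}.

Let $X,X'$ be two solutions, and stop at time $T$ or when either leaves $(-R,R)$. Take $\phi=1$ on $[-R,R]$ in \eqref{weak}. Then $D_t:=\int_{X_t}^{X'_t}Z_t(z)dz$ is a continuous local martingale started from $0$, with
\[
\frac{d\langle D\rangle_t}{dt}=\Big|\int_{X_t}^{X_t'}Z_t(z)^2dz\Big|+|Z_t(X_t)-Z_t(X'_t)|^2\le C(1+\Lambda_t)\varrho(|D_t|).
\]
Here $C$ is random and finite, because $Z$ is bounded above and away from zero on $[0,T]\times[-R,R]$. Thus $\int1_{D>0}\,\varrho(D)^{-1}d\langle D\rangle<\infty$, while $\int_{0+}da/\varrho(a)=\infty$. By \cite[Lemma IX.3.3]{RY99}, the local time of $D$ at $0$ vanishes. So $D^+$ is a nonnegative local martingale started from $0$, and hence $D^+=0$. By symmetry $D=0$. Now let $R,T\to\infty$.
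\end{proof}

\section{Proofs of the main theorems}

\subsection{Second class particles, height functions, and notation}

Let $p=\frac12(1+\sqrt\e)$ and $q=\frac12(1-\sqrt\e)$. Each bond $\{x,x+1\}$ carries a right clock of rate $p$ and a left clock of rate $q$. When a clock rings, a particle crosses the bond in that direction if the exclusion rule allows it. The \emph{basic coupling} uses the same clocks for all configurations.

Let $\eta^0\le\eta^1\le\dots\le\eta^k$ be basically coupled configurations such that $\eta^j$ has one more particle than $\eta^{j-1}$. This property persists in time. We call the site $\mathsf X^j_t$ of the extra particle the $j$-th second class particle.

The height function of $\eta^0$ is defined by $h^0_0(0)=0$ and $h^0_t(x)-h^0_t(x-1)=2\eta^0_t(x)-1$, with the rule that $h^0_t(x)$ decreases by $2$ at each right jump across $\{x,x+1\}$ and increases by $2$ at each left jump. Then
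\begin{equation}\label{step}
h^j_t(x):=h^{j-1}_t(x)+2\cdot1_{\{x\ge\mathsf X^j_t\}}
\end{equation}
is a height function for $\eta^j$ that obeys the same rule. For $x\in\e\Z$, put
\[
Z^{j,\e}_t(x):=\exp\Big(\tfrac12\log(p/q)\,h^j_{t/\e^2}(x/\e)+(1-2\sqrt{pq})\,t/\e^2\Big),\qquad X^{j,\e}_t:=\e\mathsf X^j_{t/\e^2},
\]
and interpolate linearly in $x$. Write $Z^\e=Z^{0,\e}$ and $H^\e=\log Z^\e$. Let $(U,\phi)_\e=\e\sum_{x\in\e\Z}U(x)\phi(x)$, and let $\Delta_\e\phi(x)=\e^{-2}(\phi(x+\e)+\phi(x-\e)-2\phi(x))$. G\"artner's identity, which is checked on the four possible states of a bond, says that
\begin{equation}\label{gart}
(U_t,\phi)_\e-(U_0,\phi)_\e-\sqrt{pq}\int_0^t(U_s,\Delta_\e\phi)_\e\,ds
\end{equation}
is a martingale when $U=Z^{j,\e}$, for each $j$.

\subsection{The theorem of Bertini and Giacomin}

We call the initial data \emph{admissible} if two conditions hold. First, $(H_0^\e,X_0^{1,\e},\dots,X_0^{k,\e})$ converges in law in $C(\R)\times\R^k$ to $(H_0,X_0^1,\dots,X_0^k)$, with $H_0$ admissible. Second, for all $n$ and $\alpha<1/2$ there are $C,a$ such that
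\begin{equation}\label{near}
\|Z^\e_0(x)\|_n\le Ce^{a|x|},\qquad\|Z^\e_0(x)-Z^\e_0(x')\|_n\le C|x-x'|^\alpha e^{a(|x|+|x'|)}.
\end{equation}
Examples are the alternating configuration and product measures with density $\frac12+O(\sqrt\e)$ on each half-line, with the starting sites of the second class particles emptied.

\begin{thm}[\cite{BG97}; see \cite{DT16,CST18} for this formulation]\label{bg}
For admissible data, $Z^\e$ converges in law in $D([0,T],C(\R))$ to the solution of \eqref{SHE}, for every $T$. The bounds \eqref{near} hold for $Z_t^\e$, uniformly in $\e$ and $t\le T$.
\end{thm}

By Kolmogorov's criterion, the moments of $\sup_{|x|\le R}Z_t^\e(x)$ are then bounded uniformly in $\e$ and $t\le T$.

\subsection{Main result: convergence for ASEP}

Define $Y^{j,\e}_t(x):=Z_t^{j-1,\e}(x)1_{\{x\ge X^{j,\e}_t\}}$. By \eqref{step},
\begin{equation}\label{diff}
Y^{j,\e}=\frac{Z^{j,\e}-Z^{j-1,\e}}{p/q-1}\quad\text{and}\quad Z^{j,\e}=(1+O(\sqrt\e))Z^\e\qquad\text{on }\e\Z.
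\end{equation}
So \eqref{gart} is also a martingale for $U=Y^{j,\e}$. This is a simple instance of duality for multi-species ASEP \cite{BS15}. We denote this martingale by $M^{j,\e}(\phi)$, and the one for $U=Z^\e$ by $M^{0,\e}(\phi)$. Let $B^{j,\e}$ be $X^{j,\e}-X_0^{j,\e}$ minus its compensator, and set
\[
V^{j,\e}_t(\phi):=M^{j,\e}_t(\phi)+\int_0^tZ^\e_{s-}(X^{j,\e}_{s-})\phi(X^{j,\e}_{s-})\,dB^{j,\e}_s.
\]

\begin{lem}\label{micro}
Let $\phi$ be supported in $[-R,R]$, let $S_t=\sup_{|x|\le R+1}Z^\e_t(x)$, and let $j\ge1$.
\begin{enumerate}
\item The jumps of $M^{j,\e}(\phi)$ are at most $C_\phi\e S_{t-}$, and $d\langle M^{j,\e}(\phi)\rangle_t\le C_\phi S_t^2dt$.
\item $[M^{j,\e}(\phi),M^{0,\e}(\psi)]=0$ if $\phi$ and $\psi$ have disjoint supports.
\item $d\langle V^{j,\e}(\phi)\rangle_t\le\big(C((Z_t^\e)^2,\phi^2)_\e+C_\phi\e S_t^2\big)dt$, with $C$ independent of $\phi$.
\item $B^{j,\e}$ has jumps $\pm\e$ and $d\langle B^{j,\e}\rangle_t=(1+O(\sqrt\e))dt$. For $i\ne j$, the process $[B^{i,\e},B^{j,\e}]$ is nonincreasing, and it moves only when the two particles are adjacent.
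\end{enumerate}
\end{lem}

\begin{proof}
A ring at a bond changes the height functions only at the left endpoint $x$ of that bond. This gives (2).

If the bond does not contain the $j$-th second class particle, then $X^{j,\e}$ does not move, and $(Y^{j,\e},\phi)_\e$ changes by at most $C\e^{3/2}Z^\e(x)|\phi(x)|$.

Two bonds do contain that particle. On each of them, exactly one of the two clocks moves it, and the other clock changes neither $\eta^{j-1}$ nor $\eta^j$. At such a move, the change of $(Y^{j,\e},\phi)_\e$ is $-Z^\e\phi$, evaluated at the particle, times the jump of $X^{j,\e}$, up to an error $C_\phi\e^{3/2}S_{t-}$.

Every clock rings at rate $\e^{-2}(\frac12+O(\sqrt\e))$. Summing squared jumps gives (1), (3) and the first part of (4). Finally, two second class particles jump at the same time only when they exchange places.
\end{proof}

\begin{thm}\label{asep}
For admissible data and every $T$, the process $(H^\e,X^{1,\e},\dots,X^{k,\e})$ converges in law in $D([0,T],C(\R)\times\R^k)$ to a continuous process $(H,X^1,\dots,X^k)$. Here $H$ solves \eqref{KPZ}, and $X^j$ solves \eqref{SDE} with a Brownian motion $B^j$. The initial data, $\xi$, and $B^1,\dots,B^k$ are independent. Given $\xi$ and the initial data, the $X^j$ are independent Markov processes with transition law \eqref{K}.
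\end{thm}

\begin{proof}
\emph{Tightness.} By Theorem \ref{bg}, Lemma \ref{micro} and Aldous' criterion, the processes $(Y^{j,\e},\phi)_\e$ and $B^{j,\e}$ are tight with continuous limits. Choose $\phi\ge0$ equal to $1$ on $[-R,R]$. Then
\[
(Y^{j,\e}_t,\phi)_\e=\int_{X_t^{j,\e}}^\infty Z^\e_t(z)\phi(z)\,dz+o(1)
\]
in probability, uniformly in $t\le T$. The limit of $Z^\e$ is continuous and strictly positive. So the modulus of continuity of $(X^{j,\e}\wedge R)\vee(-R)$ is controlled by those of $(Y^{j,\e},\phi)_\e$ and $Z^\e$. Thus $X^{j,\e}$ is tight as a process in $[-\infty,\infty]$, with continuous limits.

\emph{The quenched law.} Let $(Z,(X^j),(B^j))$ be a joint limit point, with its augmented natural filtration, and let $Y^j_t=Z_t1_{[X^j_t,\infty)}$. Lemma \ref{micro}, the moment bounds and Burkholder's inequality bound the fourth moments of all the martingales above. So the martingale and supermartingale properties that we use pass to the limit.

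In particular, $M^Z(\phi)$ is a martingale in the joint filtration. Its quadratic variation is $\int(Z_s^2,\phi^2)ds$, since this depends only on the law of $Z$. Therefore $\xi:=Z^{-1}dM^Z$ is a white noise in that filtration, and $Z$ solves \eqref{SHE}. Also $M^{Y^j}(\phi)$ is a martingale. By Lemma \ref{micro}(2), so is $M^{Y^j}(\phi)M^Z(\psi)$ when the supports are disjoint. Theorem \ref{rig} now shows that $X^j$ is real valued and satisfies \eqref{quenched}.

\emph{The equation.} Drop the index $j$. By Lemma \ref{micro}(4), $B$ is a Brownian motion. The stochastic integrals in $V^\e(\phi)$ converge by \cite{KP91}. By Lemma \ref{micro}(3), the continuous martingale
\[
L(\phi):=M^Y(\phi)-\iint Y\phi\,d\xi+\int Z_s(X_s)\phi(X_s)dB_s
\]
satisfies $d\langle L(\phi)\rangle_t\le C(Z_t^2,\phi^2)dt$. It is linear in $\phi$. As in the proof of \eqref{loc1}, it is constant while $X$ is outside a compact interval containing $\operatorname{supp}\phi$.

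Write $L(\phi)=\sum_iL(\phi\chi_i)$, using a partition of unity at scale $\delta$ with bounded overlap. At each time only boundedly many terms move, so $d\langle L(\phi)\rangle_t\le C\delta\|Z_t\phi\|_\infty^2dt$. Letting $\delta\to0$ gives $L(\phi)=0$, which is \eqref{weak}. The orthogonality statement of Theorem \ref{rig}, with $\phi=1$ on larger and larger intervals, then shows that $B$ is orthogonal to $\xi$.

\emph{Independence.} Let $i\ne j$. By Lemma \ref{micro}(4), $\langle B^i,B^j\rangle$ is nonincreasing and is constant while $X^i\ne X^j$. The process $D=(Y^i-Y^j,\phi)$ is a continuous semimartingale, so $\int1_{D=0}\,d\langle D\rangle=0$. On $\{X^i=X^j\}$ we have $D=0$, and by \eqref{weak},
\[
d\langle D\rangle=(Z\phi)(X^i)^2\,d\langle B^i-B^j\rangle\ge2(Z\phi)(X^i)^2\,dt.
\]
Hence $\{t:X^i_t=X^j_t\}$ has Lebesgue measure zero. Since $\langle B^i,B^j\rangle$ is absolutely continuous, it vanishes. By L\'evy's characterization, $B^1,\dots,B^k$, $\xi$ and $\F_0$ are independent.

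By Proposition \ref{pu} and the Yamada-Watanabe theorem in the form of \cite{Kur14}, $X^j$ is a uniquely determined measurable function of $(H_0,X^j_0,\xi,B^j)$. This gives the conditional independence and identifies the law of the limit point.
\end{proof}

\subsection{Zero-range processes in equilibrium}

Let $g:\Z_{\ge0}\to[0,\infty)$ be nondecreasing with bounded increments, and let $g(0)=0<g(1)$. We assume the spectral gap hypothesis of \cite{GJS15}. As explained there, it holds for $g(n)=n^\alpha$ with $0<\alpha<1$, for $g(n)=1_{n\ge1}$, and whenever $\inf_n(g(n+n_0)-g(n))>0$ for some $n_0$.

Let $\nu$ be the product measure of density $\rho>0$ whose marginal is proportional to $\Phi^n/(g(1)\cdots g(n))$, where $\Phi=\Phi(\rho)$. Its one-site variance is $\chi=\Phi/\Phi'$, and
\begin{equation}\label{palm}
\E_\nu[g(\eta(x))F(\eta)]=\Phi\,\E_\nu[F(\eta+\delta_x)].
\end{equation}
Assume that $\Phi''(\rho)\ne0$, and set
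\[
\kappa=\sqrt{\e/\chi},\qquad\gamma=-\kappa\,\Phi'/\Phi'',\qquad p=\tfrac12(1+\gamma),\qquad q=\tfrac12(1-\gamma).
\]
This choice only normalizes the limit. Any other nonzero multiple of $\sqrt\e$ reduces to it by rescaling $\e$ and reflecting space.

A particle leaves $x$ to the right at rate $pg(\eta(x))/(\Phi'\e^2)$ and to the left at rate $qg(\eta(x))/(\Phi'\e^2)$. We start from $\eta_0\sim\nu$. The second class particle $\mathsf X$ starts at $0$ and jumps at the same rates with $g(\eta(x))$ replaced by $g(\eta(x)+1)-g(\eta(x))$. Then $\eta$ and $\eta+\delta_{\mathsf X}$ are basically coupled zero-range processes. Second class particles placed in the same $\eta$ and driven by the same clocks move together once they meet, so they keep their order.

At time $t$ we identify the site $x$ with the point $\e x-\gamma t/\e$. Let $X^\e_t$ be the point corresponding to $\mathsf X_t$, and let
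\[
u^\e_t(\phi)=\kappa\sum_x\phi(\e x-\gamma t/\e)(\eta_t(x)-\rho).
\]
Let $\M^\e(\phi)$ be the Dynkin martingale of $u^\e(\phi)$. Let $H_t^\e$ be the right-continuous antiderivative of $u^\e_t$ that vanishes at $0$. Adding a particle at the point $x$ adds $\kappa1_{[x,\infty)}$ to $H^\e_t$, up to a constant.

Gon\c calves, Jara and Sethuraman proved that limit points of $u^\e$ are energy solutions. Gubinelli and Perkowski proved that such a solution is the Hopf-Cole solution driven by its own martingale part. Together these give the following.

\begin{thm}[\cite{GJS15,GP18}]\label{gjs}
The pair $(u^\e,\M^\e)$ converges in law in $D([0,T],\mathcal S'(\R)^2)$ to $(u,\M)$. Here $u=\partial_xH$, the field $H$ solves \eqref{KPZ} started from a standard two-sided Brownian motion, and $\M_t(\phi)=-\int_0^t\!\int\phi'\,d\xi$.
\end{thm}

By Donsker's theorem, $H_t^\e$ also converges locally uniformly to $H_t-H_t(0)$ at each fixed time, jointly with the above.

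\begin{thm}\label{zrp}
The finite-dimensional distributions of $(u^\e,X^\e)$ converge to those of $(u,X)$. Given $H_0$ and $\xi$, the process $X$ is Markov, starts at $0$, and has transition law \eqref{K}.
\end{thm}

We begin with bounds on increments. Let $m(t)=\E H_t(0)^2$. By \eqref{mom} and the negative moment bounds for $Z$ \cite{HL22}, $m$ is locally bounded and $m(0+)=0$.

\begin{lem}\label{sand}
For $L>0$ we have $\limsup_{\e\to0}\PP(|X^\e_t|>L)\le Cm(t)/L$. For $s<t$ and $0<r\le1\le L$,
\[
\limsup_{\e\to0}\PP(|X_t^\e-X^\e_s|>3r)\le Cm(s)/L+CL\,m(t-s)/r^2.
\]
\end{lem}

\begin{proof}
Let $\hat\PP$ be the law of the process when $\eta_0(0)$ is drawn instead from $\hat\nu(n)=\chi^{-1}\sum_{i>n}(i-\rho)\nu(i)$. Summation by parts gives the identity $\operatorname{Cov}(\eta_t(x),\eta_0(0))=\chi\hat\PP(\mathsf X_t=x)$ of \cite{BS07}. We have $\hat\nu(n)>0$ for all $n$. For $n\ge\rho$,
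\[
\chi\hat\nu(n)\ge(n+1-\rho)\,\nu(n)\Phi/g(n+1)\ge c\,\nu(n).
\]
Hence $\PP\le C\hat\PP$.

Take $\phi$ supported in $[-L/2,L/2]$ with $\|\phi\|_2=1$ and $\|\phi'\|_1\le CL^{-1/2}$. Then
\[
\E[u_t^\e(\phi)u_0^\e(\phi)]=\hat\E\int\phi(x)\phi(x+X_t^\e)dx+o(1)\le\hat\PP(|X^\e_t|\le L)+o(1).
\]
The fields have bounded fourth moments, so the left side converges to $1-\frac12\E(H_t-H_0,\phi')^2$. The field $H_t-H_0$ is stationary in space, so this limit is at least $1-\frac12\|\phi'\|_1^2m(t)$. This proves the first bound.

For the second bound, start auxiliary second class particles at time $s$ from the sites nearest to the multiples of $r$ in $[-L-2,L+2]$. There are at most $CL/r$ of them. By stationarity, the displacement of each has the law of $X^\e_{t-s}$. Suppose that $|X_s^\e|\le L$ and that each auxiliary particle is displaced by at most $r$. Since $X^\e$ stays between two consecutive ones, it is displaced by at most $3r$. A union bound finishes the proof.
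\end{proof}

Fix a subsequence along which $(u^\e,\M^\e)$ and the values of $X^\e$ at rational times converge jointly. By Lemma \ref{sand}, the limit $X$ extends to a real valued, stochastically continuous process, and the convergence holds at all finite sets of times. Let $(\F_t)$ be the augmented filtration of $(u,\M,X)$. Each $\M^\e(\phi)$ is a martingale in the filtration of $(\eta,\mathsf X)$. Hence $\xi$ is a white noise in $(\F_t)$.

We test against functionals that do not see additive constants:
\begin{equation}\label{Psi}
\Psi(H)=F(\ell_1(H),\ell_2(H)),\qquad\ell_i(H)=\log(e^H,\phi_i)-(H,\psi).
\end{equation}
Here $F\in C_b^2(\R^2)$, and $\phi_1,\phi_2,\psi$ are nonzero nonnegative test functions supported in some $[-R,R]$, with $\int\psi=1$. The derivative of $\Psi$ is
\[
\Psi'(H;y)=\sum_{i=1,2}\partial_iF(\ell_1,\ell_2)\Big(\frac{e^{H(y)}\phi_i(y)}{(e^H,\phi_i)}-\psi(y)\Big).
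\]
It has integral zero and bounded $L^1$ norm. Uniformly in $H$ and $x$,
\begin{equation}\label{taylor}
\Psi(H+\kappa1_{[x,\infty)})-\Psi(H)=\kappa\int_x^\infty\Psi'(H;y)dy+O(\kappa^2),
\end{equation}
and the left side vanishes for $|x|>R$.

Fix $\Psi$ and $t>0$. For $s<t$, let $\Psi^\e_s(\eta)=\E[\Psi(H^\e_t)|\eta_s=\eta]$. The response to one extra particle is
\[
f^\e_s(\eta,x):=\kappa^{-1}\big(\Psi_s^\e(\eta+\delta_x)-\Psi^\e_s(\eta)\big).
\]
We regard it as a function of the point $x$, interpolated linearly. The basic coupling and \eqref{taylor} give
\begin{equation}\label{resp}
f_s^\e(\eta,x)=\E\Big[\int_{X^\e_t}^\infty\Psi'(H_t^\e;y)dy\,\Big|\,\eta_s=\eta,\ X^\e_s=x\Big]+O(\kappa).
\end{equation}
Moreover $|f_s^\e(\eta,x)|\le C\,\PP(|X_t^\e|\le R\,|\,\eta_s=\eta,X_s^\e=x)$. By translation invariance of $\nu$,
\begin{equation}\label{L1}
\E_\nu\int_\R|f_s^\e(\eta,x)|dx\le C.
\end{equation}

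The continuum counterpart of $f^\e_s$ is
\[
f_s(u_s,x):=\E[\Gamma_s(x)|\F_s],\qquad\Gamma_s(x):=\int\Psi'(H_t;y)K_{s,t}(x,y)dy.
\]
It depends on $\F_s$ only through $u_s$, because the later noise is independent of $\F_s$. It is bounded, and it tends to $0$ as $|x|\to\infty$ because $\int\Psi'=0$.

The Malliavin derivative of $H_t(y)$ at $(s,x)$ is $\mathcal Z(t,y|s,x)Z_s(x)/Z_t(y)=-\partial_xK_{s,t}(x,y)$. The chain rule for the logarithm is justified here by the negative moment bounds of \cite{HL22}. The Clark-Ocone formula therefore reads
\begin{equation}\label{CO}
\Psi(H_t)=\E[\Psi(H_t)|u_0]-\int_0^t\!\!\int\partial_xf_s(u_s,x)\,\xi(ds,dx).
\end{equation}

The next lemma says that $f^\e$ converges to $f$ uniformly in $x$ on compact sets. This uniformity lets us evaluate $f^\e$ at the second class particle without knowing the law of the environment around it. As in homogenization theory, strong convergence of gradients comes from an energy identity.

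\begin{lem}\label{strong}
There are numbers $\omega(L)\to0$ as $L\to\infty$ with the following property. For each $L\ge1$ there is a bounded continuous function $G(s,u,x)$, depending on $u$ through finitely many test functions, such that
\begin{align*}
\limsup_{\e\to0}\E\int_0^t\sup_{|x|\le L}|f^\e_s(\eta_s,x)-G(s,u^\e_s,x)|\,ds&\le\omega(L),\\
\E\int_0^t\sup_{|x|\le L}|f_s(u_s,x)-G(s,u_s,x)|\,ds&\le\omega(L).
\end{align*}
\end{lem}

\begin{proof}
Let $\delta>0$. Derivatives of test functions are dense in $L^2(\R)$. So we can choose test functions $\zeta_i$ and bounded Lipschitz cylinder functions $G_0(u)$ and $G_i(s,u)$, $1\le i\le n$, such that $\tilde G=\sum_{i\ge1}G_i(s,u)\zeta_i(x)$ satisfies
\begin{equation}\label{appr}
\E\big|\E[\Psi(H_t)|u_0]-G_0(u_0)\big|^2+\E\int_0^t\|\partial_x(f_s-\tilde G)\|_{L^2}^2ds\le\delta^2.
\end{equation}
Consider
\[
\Theta^\e:=\Psi(H^\e_t)-G_0(u^\e_0)-\sum_{i\ge1}\int_0^tG_i(s,u^\e_{s-})\,d\M^\e_s(\zeta_i).
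\]
By Theorem \ref{gjs} and \cite{KP91}, it converges in law to the same expression in $(u,\M)$. Its fourth moments are bounded, by Burkholder's inequality and stationarity. So \eqref{CO} and \eqref{appr} give $\limsup\E|\Theta^\e|^2\le\delta^2$.

Now represent $\Theta^\e-\E[\Theta^\e|\eta_0]$ as an integral against the compensated Poisson clocks \cite{LP11}. Let $\eta^x$ be $\eta$ after a jump from $x$ to the next site $x+\e$, and let $\nabla a(x)=a(x+\e)-a(x)$. The integrand attached to this jump at time $s$ is $\Psi^\e_s(\eta^x)-\Psi_s^\e(\eta)-\kappa\nabla\tilde G(s,u^\e_s,x)$. Keeping only right jumps in the It\^o isometry, we obtain
\[
\frac p{\Phi'\e^2}\int_0^t\sum_x\E_\nu\Big[g(\eta(x))\big(\Psi^\e_s(\eta^x)-\Psi^\e_s(\eta)-\kappa\nabla\tilde G(s,u_s^\e,x)\big)^2\Big]ds\le\E|\Theta^\e|^2.
\]
Apply \eqref{palm}. The difference of the $\Psi_s^\e$ becomes
\[
\Psi_s^\e(\eta+\delta_{x+\e})-\Psi^\e_s(\eta+\delta_x)=\kappa\nabla f^\e_s(\eta,x),
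\]
while each $G_i$ changes by $O(\kappa)$. Since $\Phi\kappa^2/\Phi'=\e$ and $p\to\frac12$, it follows that
\begin{equation}\label{H1}
\limsup_{\e\to0}\E\int_0^t\big\|\partial_x\big(f_s^\e(\eta_s,\cdot)-\tilde G(s,u^\e_s,\cdot)\big)\big\|_{L^2}^2ds\le2\delta^2.
\end{equation}

Let $G$ be $\tilde G$ minus its average over $x\in[-L,L]$. For any $a\in H^1([-L,L])$,
\[
\sup_{|x|\le L}|a-G|\le\sqrt{2L}\,\|\partial_x(a-\tilde G)\|_{L^2([-L,L])}+\frac1{2L}\int_{-L}^L|a|.
\]
For $a=f^\e_s$ use \eqref{H1} and \eqref{L1}. For $a=f_s$ use \eqref{appr} and the decay of $f_s$ at infinity. Taking $\delta=1/L$ proves the lemma.
\end{proof}

\begin{prop}\label{key}
For all $\Psi$ as in \eqref{Psi} and all $s<t$,
\begin{equation}\label{ident}
\E\Big[\int\Psi'(H_t;y)\big(1_{\{y\ge X_t\}}-K_{s,t}(X_s,y)\big)dy\,\Big|\,\F_s\Big]=0.
\end{equation}
\end{prop}

\begin{proof}
Let $A$ be a bounded continuous function of finitely many coordinates of $(u,\M,X)$ at times up to $s$, and let $A^\e$ be its discrete version. For $s<r<t$, the Markov property and \eqref{resp} give
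\[
\E\Big[A^\e\int_{X^\e_t}^\infty\Psi'(H^\e_t;y)dy\Big]=\E[A^\e f^\e_r(\eta_r,X^\e_r)]+O(\kappa).
\]
Average over $r\in[s,s+\theta]$, where $0<\theta<t-s$. On the right, insert a continuous cutoff of $X_r^\e$ that is supported in $[-L,L]$ and equals $1$ on $[-L/2,L/2]$. By Lemma \ref{sand} this costs $O(1/L)$ in the limit. Use Lemma \ref{strong} to replace $f^\e$ by $G$, let $\e\to0$, and then replace $G$ by $f$. This costs $O(\omega(L)/\theta)$. Letting $L\to\infty$ gives
\[
\E\Big[A\int_{X_t}^\infty\Psi'(H_t;y)dy\Big]=\frac1\theta\int_s^{s+\theta}\E[Af_r(u_r,X_r)]dr=\frac1\theta\int_s^{s+\theta}\E[A\Gamma_r(X_r)]dr.
\]

Put $Y_r=Z_r1_{[X_r,\infty)}$. By linearity and positivity of the stochastic heat equation,
\[
\E|Z_t^{r,X_r}(y)-Z_t^{s,X_s}(y)|\le\int p_{t-r}(y-z)\,\E|Y_r(z)-Z_r^{s,X_s}(z)|\,dz.
\]
This tends to $0$ as $r\downarrow s$, because $X$ is stochastically continuous. So $\Gamma_r(X_r)\to\Gamma_s(X_s)$ in $L^1$. Letting $\theta\to0$ proves \eqref{ident} for the natural filtration. The same right continuity extends it to the augmented filtration.
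\end{proof}

\begin{proof}[Proof of Theorem \ref{zrp}]
We verify the hypotheses of Theorem \ref{rig}. Fix $s<t$ and write $\tilde Z=Z^{s,X_s}$.

The first task is to remove the term $(H,\psi)$ from $\ell_i$. Identity \eqref{ident} holds with $F$ replaced by $F(\cdot+c,\cdot+c)$ for every constant $c$. By approximation with simple random variables, it also holds for $\F_s$-measurable $c$. Take $\psi=\psi_n=n^{-1}\psi_1(\cdot/n)$, with $\psi_1$ supported in $[-2,-1]$, and take
\[
c=(H_s,\psi_n)+\E[H_t(0)-H_s(0)].
\]
The field $H_t-H_s$ is integrable. It is stationary and ergodic in space, being a shift-covariant function of the white noises $u_0$ and $\xi$. So $\ell_i(H_t)+c\to\log(Z_t,\phi_i)$ in probability as $n\to\infty$. By Lemma \ref{tail}, the part of \eqref{ident} that is integrated against $\psi_n$ tends to $0$. We are left with
\[
\E\Big[\sum_{i=1,2}\partial_iF\big(\log(Z_t,\phi_1),\log(Z_t,\phi_2)\big)\frac{(Y_t-\tilde Z_t,\phi_i)}{(Z_t,\phi_i)}\,\Big|\,\F_s\Big]=0.
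\]

The ratios here are at most $1$ in absolute value. By \eqref{mom} and truncation, we may therefore take $F=e^{a_1}$ and $F=e^{a_1+a_2}$. Define
\[
Q^U_t(\phi,\psi):=(U_t,\phi)(Z_t,\psi)+(U_t,\psi)(Z_t,\phi).
\]
By linearity we obtain, for all test functions $\phi,\psi$,
\begin{equation}\label{two}
\E[(Y_t-\tilde Z_t,\phi)|\F_s]=0,\qquad\E[Q_t^Y(\phi,\psi)-Q^{\tilde Z}_t(\phi,\psi)|\F_s]=0.
\end{equation}

The first identity says that $\E[(Y_t,\phi)|\F_s]=(Y_s,p_{t-s}*\phi)$. Hence $M^Y(\phi)$ is a martingale, which is condition (1). In particular $(Y,\phi)$ has a c\`adl\`ag modification. Since $Z$ is continuous and positive, $X$ then has a c\`adl\`ag modification in $[-\infty,\infty]$, and we use this version.

Now let $\phi,\psi$ have disjoint supports. The fields $\tilde Z$ and $Z$ solve the stochastic heat equation with the same noise, and $\phi\psi=0$. By It\^o's formula,
\begin{equation}\label{Q}
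Q_t^U(\phi,\psi)-\frac12\int_s^t\big(Q^U_r(\phi'',\psi)+Q_r^U(\phi,\psi'')\big)dr,\qquad t\ge s,
\end{equation}
is a martingale for $U=\tilde Z$. By \eqref{two}, the expression \eqref{Q} has the same conditional expectation given $\F_s$ for $U=Y$, namely $Q^Y_s(\phi,\psi)$. As $s$ is arbitrary, \eqref{Q} is a martingale for $U=Y$ as well.

By the product rule, this martingale differs from a local martingale by the process $[M^Y(\phi),M^Z(\psi)]+[M^Y(\psi),M^Z(\phi)]$. That process is continuous and of finite variation, so it vanishes. This is condition (2).

Theorem \ref{rig} gives \eqref{quenched}, which determines the finite-dimensional distributions of $(u,X)$. All subsequential limits therefore agree.
\end{proof}

\subsection{Other models and further problems}

For zero-range processes we have proved convergence only in equilibrium and only in finite-dimensional distributions. The limit has a continuous version, since it has the law found in Theorem \ref{asep} for Bernoulli data. Tightness of the paths would require better tail bounds than those of Lemma \ref{sand}, and we leave it open.

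The proof in Subsection 3.4 uses little about the model: stationary convergence together with the martingale part, the fact that second class particles keep their order, and the identity \eqref{palm}. It should extend to other nearest-neighbor attractive systems, once \eqref{palm} is replaced by an argument that moves a particle past full sites. We have not carried this out. Long jumps destroy the ordering and need a further idea.

Finally, one expects $T^{-2/3}X_{Tt}$ to converge, up to constants, to the competition interface of the directed landscape studied in \cite{RV25}. Formula \eqref{K} reduces this to a question about the stochastic heat equation alone.

\end{document}
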